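\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ang}[1]{\langle#1\rangle}
\newcommand{\srank}{\mathrm{srank}}
\newcommand{\hrank}{\mathrm{hrank}}

\begin{document}

\title[A refinement of Ramanujan's congruences modulo prime powers]
{On a Refinement of Ramanujan's Partition Congruences
Modulo All Powers of $5$, $7$ and $11$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11P83; Secondary 05A17, 11F33, 20C30}
\keywords{partitions, $t$-cores, hooks, srank, BG-rank, Ramanujan's congruences}

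\begin{abstract}
Andrews refined Ramanujan's partition congruence modulo $5$ by means of
Stanley's srank. Berkovich and Garvan refined it further by means of the
BG-rank, and asked for analogues modulo $7$ and $11$. Neither of these
refinements holds modulo $25$.

For $\ell=5$, $7$, $11$ we introduce a statistic, the hook-rank, built from
the numbers of hook lengths divisible by $\ell,\ell^2,\ell^3,\dots$. We prove
that it refines the congruences of Ramanujan, Watson and Atkin modulo all
powers of $\ell$, with no loss in the modulus: if $24n\equiv1\pmod{\ell^k}$,
then the number of partitions of $n$ with any given hook-rank is divisible by
$5^k$, $7^{\lfloor k/2\rfloor+1}$ or $11^k$, respectively. The proof treats
the three primes together, computes no modular equation, and does not assume
the classical congruences. Finally, we show that a large family of statistics
of $t$-cores refines the same congruences up to a bounded factor.
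\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Write $p(n)$ for the number of partitions of $n$. Ramanujan's congruences
\begin{align}
p(5n+4)&\equiv0\pmod5,\label{eq:ram5}\\
p(7n+5)&\equiv0\pmod7,\label{eq:ram7}\\
p(11n+6)&\equiv0\pmod{11}\label{eq:ram11}
\end{align}
are the first members of three infinite families. Throughout this paper
$\ell$ is one of $5$, $7$, $11$, and for $k\ge1$ we put
\[
e(k)=\begin{cases}
k,&\text{if $\ell=5$ or $11$},\\
\lfloor k/2\rfloor+1,&\text{if $\ell=7$}.
\end{cases}
\]
Watson \cite{W}, for $\ell=5,7$, and Atkin \cite{At}, for $\ell=11$, proved
Ramanujan's conjecture in the corrected form
\begin{equation}\label{eq:RWA}
p(n)\equiv0\pmod{\ell^{e(k)}}\qquad\text{if}\quad 24n\equiv1\pmod{\ell^k}.
\end{equation}

Much is known about the combinatorics of \eqref{eq:ram5}--\eqref{eq:ram11}.
Dyson's rank \cite{Dy}, \cite{ASD} accounts for the first two congruences. The
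crank of Andrews and Garvan \cite{AG} accounts for all three, as do the
$t$-core cranks of Garvan, Kim and Stanton \cite{GKS}.

A statistic is said to \emph{refine} a congruence if the congruence remains
true when we count only the partitions on which the statistic has a prescribed
value. Garvan \cite{G1} showed that the parity of the crank refines
\eqref{eq:ram5}. Andrews \cite{An} proved the same for the residue modulo $4$
of Stanley's statistic \cite{St}
\[
\srank(\pi)=\mathcal O(\pi)-\mathcal O(\pi'),
\]
in which $\mathcal O$ counts odd parts and $\pi'$ is the conjugate of $\pi$.
Berkovich and Garvan \cite{BG} strengthened Andrews' theorem by showing that
\eqref{eq:ram5} is refined by the BG-rank. This is the number of odd parts in
odd positions minus the number of odd parts in even positions. They ended their
paper by asking for an analogue that refines \eqref{eq:ram7} and
\eqref{eq:ram11}.

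One would like to refine the whole of \eqref{eq:RWA}. The srank and the
BG-rank both fail at the second step. The $1575$ partitions of $24$ fall into
classes of sizes $1165$ and $410$ under the srank modulo $4$, and into classes
of sizes $1165$, $300$ and $110$ under the BG-rank. For the parity of the crank,
Choi, Kang and Lovejoy \cite{CKL} proved that
\begin{equation}\label{eq:CKL}
M_e(n)\equiv M_o(n)\equiv0\pmod{5^{\alpha+1}}
\qquad\text{if}\quad24n\equiv1\pmod{5^{2\alpha+1}},
\end{equation}
where $M_e(n)$ and $M_o(n)$ count the partitions of $n$ with even and odd
crank. This retains about half of the exponent in \eqref{eq:RWA}. Chen, Chen
and Garvan \cite{CCG} call it a weak refinement, and obtain related results for
powers of $7$ and for the parity of the rank. For one fixed $k$, the size of the
$\ell^k$-core refines \eqref{eq:RWA} for formal reasons (compare \cite{GO}),
but this statistic changes with $k$. We know of no earlier statistic that has
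been shown to refine \eqref{eq:RWA}, with its full modulus, for all $k$ at
once.

Our first goal is to give such a statistic for each of the three primes. Let
$w_t(\pi)$ be the number of cells of $\pi$ whose hook length is divisible by
$t$. For partitions of a given number, the BG-rank is equivalent to $w_2$, and
the srank modulo $4$ is equivalent to $w_2$ modulo $2$. The new statistic, which
we call the hook-rank, records the residues modulo $\ell$ of
\[
w_\ell(\pi),\quad w_{\ell^2}(\pi),\quad w_{\ell^3}(\pi),\quad\dots
\]
when $\ell=5$ or $7$, and their quadratic characters when $\ell=11$. Let
$p_{\ell,m}(n)$ be the number of partitions of $n$ with hook-rank $m$. We prove
that for every $m$ and every $k\ge1$
\begin{equation}\label{eq:main}
p_{\ell,m}(n)\equiv0\pmod{\ell^{e(k)}}
\qquad\text{if}\quad 24n\equiv1\pmod{\ell^k}.
\end{equation}
Thus the question of Berkovich and Garvan has a positive answer for the entire
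family \eqref{eq:RWA}. For the moduli $\ell$ and $\ell^2$ the congruence
\eqref{eq:main} follows easily from \eqref{eq:RWA}. The substance lies in the
higher powers, where our proof is analytic and not bijective.

Our second goal is to show that refinements become plentiful if a bounded loss
is allowed. When $t$ is a power of $\ell$, every symmetric, scale-invariant
condition on the $t$-core modulo a power of $\ell$ gives a refinement of
\eqref{eq:RWA} with exponent $e(k)-c$, where $c$ does not depend on $k$.

The combinatorial tool is the core tower \cite{Ol}. The analytic tool is the
principle, due to Dwork \cite{Dw} and Katz \cite{K}, that Atkin's operator $U$
improves the $\ell$-adic convergence of a modular function. For the $\ell$-adic
view of $p(n)$ itself see Folsom, Kent and Ono \cite{FKO} and Calegari
\cite{Ca}. Congruences modulo powers of $\ell$ for the number of $\ell$-cores
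appear in \cite{GKS} and \cite{G2}. The asymptotic distribution of $w_t$ in
residue classes was found by Bringmann, Craig, Males and Ono \cite{BCMO}.

In Section \ref{sec:hrank} we define the hook-rank, state the main theorem and
illustrate it. In Section \ref{sec:cores} we use $t$-cores to reduce the theorem
to a recursion for modular functions. The estimates needed to control this
recursion occupy Sections \ref{sec:size} and \ref{sec:U}, and the proof is
completed in Section \ref{sec:proof}. Section \ref{sec:general} contains the
generalization to other statistics of $t$-cores.

\section{The hook-rank}\label{sec:hrank}

The hook length of a cell in the diagram of $\pi$ is one more than the number
of cells lying directly to its right or directly below it. Let $\abs{\pi}$ be
the sum of the parts of $\pi$, and let $\pi_{t\text{-core}}$ be its $t$-core.
Then \cite[\S2.7]{JK}
\begin{equation}\label{eq:weight}
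\abs{\pi}=\abs{\pi_{t\text{-core}}}+t\,w_t(\pi).
\end{equation}
If $\pi$ has BG-rank $j$, then by \cite[\S\S3.2 and 7]{BG}
\[
\abs{\pi}=j(2j-1)+2w_2(\pi),\qquad \srank(\pi)\equiv2w_2(\pi)\pmod4.
\]
These are the equivalences mentioned in the introduction.

For an integer $w$ we put
\[
[w]_\ell=\begin{cases}
\text{the least nonnegative residue of $w$ modulo $\ell$},
&\text{if $\ell=5$ or $7$},\\
\text{the Legendre symbol $\left(\frac{w}{11}\right)$},&\text{if $\ell=11$}.
\end{cases}
\]
The \emph{hook-rank} of $\pi$ is the finite sum
\begin{equation}\label{eq:hrank}
\hrank_\ell(\pi)=\sum_{i\ge1}[w_{\ell^i}(\pi)]_\ell\;\ell^{\,i-1}.
\end{equation}
Each digit $[w_{\ell^i}(\pi)]_\ell$ can be recovered from this sum.

For example, the hook lengths of $\pi=(1^{30},20^1)$ are $50$, the numbers
$1,\dots,19$, and the numbers $1,\dots,30$. Hence $w_5=10$, $w_{25}=2$, $w_7=6$
and $w_{11}=3$, so that
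\[
\hrank_5(\pi)=0+2\cdot5=10,\qquad\hrank_7(\pi)=6,\qquad\hrank_{11}(\pi)=1.
\]

Here is our main result.

\begin{theorem}\label{thm:main}
Let $\ell=5$, $7$ or $11$, let $k\ge1$, and suppose that
$24n\equiv1\pmod{\ell^k}$. Then for every integer $m$, the number
$p_{\ell,m}(n)$ of partitions $\pi$ of $n$ with $\hrank_\ell(\pi)=m$ is
divisible by $\ell^{e(k)}$.
\end{theorem}

Table \ref{table1} shows the first case with modulus $125$. The
$169229875$ partitions of $99$ fall into twenty classes, and the size of each
class is a multiple of $125$.

\begin{table}[ht]
\caption{The numbers $p_{5,m}(99)/125$, where $m=r_1+5r_2$}\label{table1}
\[
\renewcommand\arraystretch{1.15}
\begin{array}{|c|r|r|r|r|r|}
\hline
&r_1=0&r_1=1&r_1=2&r_1=3&r_1=4\\
\hline
r_2=0&53423&55759&59404&59204&68484\\
r_2=1&95675&107775&127650&127150&178650\\
r_2=2&33740&48370&71120&77420&144970\\
r_2=3&715&2145&5720&9295&27170\\
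\hline
\end{array}
\]
\end{table}

The residue of $w_5$ modulo $5$ cannot be replaced by its residue modulo $25$.
Indeed, the partitions of $99$ with $w_5\equiv0\pmod{25}$ are the $5$-cores of
$99$, and there are $75$ of them.

By the hook formula, the exponent of $\ell$ in the degree of the irreducible
character of $S_n$ indexed by $\pi$ is the exponent of $\ell$ in $n!$ minus
$\sum_{i\ge1}w_{\ell^i}(\pi)$. Adding up classes in Theorem \ref{thm:main}, we
obtain the following.

\begin{corollary}
Let $\ell=5$ or $7$, let $24n\equiv1\pmod{\ell^k}$, and let $r$ be an integer.
Then $\ell^{e(k)}$ divides both
\begin{enumerate}
\item[(i)] the number of partitions $\pi$ of $n$ with
$w_\ell(\pi)\equiv r\pmod\ell$, and
\item[(ii)] the number of irreducible characters $\chi$ of $S_n$ for which the
exponent of $\ell$ in $\chi(1)$ is congruent to $r$ modulo $\ell$.
\end{enumerate}
\end{corollary}

\section{$t$-cores}\label{sec:cores}

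\subsection{Preliminaries}
We write $(q)_\infty=\prod_{n\ge1}(1-q^n)$ and
$(q^t;q^t)_\infty=\prod_{n\ge1}(1-q^{tn})$. Littlewood's bijection
\cite[\S2.7]{JK} sends a partition $\pi$ to its $t$-core and its $t$-quotient,
which is an arbitrary $t$-tuple of partitions. The hook lengths of $\pi$ that
are divisible by $t$ are exactly $t$ times the hook lengths of the partitions in
the quotient. By \eqref{eq:weight}, the generating function for $t$-cores is
\begin{equation}\label{eq:coregf}
C_t(q)=\frac{(q^t;q^t)_\infty^t}{(q)_\infty}.
\end{equation}

Take $t=\ell$, apply the bijection to each member of the quotient, and continue
in this way. The result is the \emph{$\ell$-core tower} of $\pi$ \cite{Ol}. Its
$i$-th layer ($i\ge0$) is an $\ell^i$-tuple of $\ell$-cores. Every sequence of
such tuples with only finitely many nonempty entries comes from exactly one
partition. If $\beta_i$ is the total size of the $i$-th layer, then the
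statement about hook lengths gives
\begin{equation}\label{eq:tower}
\abs{\pi}=\sum_{j\ge0}\ell^j\beta_j,\qquad
w_{\ell^i}(\pi)=\sum_{j\ge i}\ell^{j-i}\beta_j\equiv\beta_i\pmod\ell.
\end{equation}
There are $\ell$-cores of every size \cite{GO}. So for $\ell=5$ and $7$ the
hook-rank takes each of the values $0,1,\dots,\lfloor n/\ell\rfloor$ on the
partitions of $n$.

\subsection{The generating function}
Call a function $\phi:\Z\to\Z$ \emph{admissible} if it has period $\ell$ and,
when $\ell=11$, satisfies $\phi(d^2w)=\phi(w)$ for all $d$ prime to $11$. We put
$\phi*\sum a(n)q^n=\sum\phi(n)a(n)q^n$. For a positive multiple $t$ of $\ell$ we
define
\begin{equation}\label{eq:rho}
\rho_{\phi,t}(q)=(q)_\infty^t\cdot\bigl(\phi*(q)_\infty^{-t}\bigr)\in\Z[[q]].
\end{equation}
Modulo $\ell$, the series $(q)_\infty^{-t}$ involves only powers of $q^\ell$.
Hence
\begin{equation}\label{eq:rhocong}
\rho_{\phi,t}\equiv\phi(0)\pmod\ell.
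\end{equation}

Now fix a value $m=\sum_{i\ge1}r_i\ell^{i-1}$ of the hook-rank, with digits
$r_i$ as in \eqref{eq:hrank}. Let $\phi_i(w)$ be $1$ if $[w]_\ell=r_i$, and $0$
otherwise. These functions are admissible. We put $\rho_0=1$ and
$\rho_i=\rho_{\phi_i,\ell^i}$ for $i\ge1$.

\begin{lemma}\label{lem:gf}
We have
\[
\sum_{n\ge0}p_{\ell,m}(n)q^n=\frac1{(q)_\infty}\prod_{i\ge1}\rho_i(q^{\ell^i}).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:tower}, the left side is
\[
C_\ell(q)\prod_{i\ge1}\bigl(\phi_i*C_\ell^{\,\ell^i}\bigr)(q^{\ell^i}).
\]
The product converges formally, since $\phi_i(0)=1$ for large $i$. The operation
$f\mapsto\phi_i*f$ commutes with multiplication by a series in $q^\ell$. So
\eqref{eq:coregf} gives $\phi_i*C_\ell^{\,\ell^i}=\rho_i\,C_\ell^{\,\ell^i}$.
Finally, $\prod_{i\ge0}C_\ell(q^{\ell^i})^{\ell^i}$ telescopes to
$1/(q)_\infty$.
\end{proof}

\subsection{The dissection}
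Let $\tau$ lie in the upper half-plane $\HH$, and put $q=e^{2\pi i\tau}$,
$\eta(\tau)=q^{1/24}(q)_\infty$ and $\Delta=\eta^{24}$. We need the two
functions
\[
s(\tau)=\frac{\Delta(\ell\tau)}{\Delta(\tau)}=q^{\ell-1}+\cdots,\qquad
u(\tau)=\frac{\eta(\ell^2\tau)}{\eta(\tau)}=q^{(\ell^2-1)/24}+\cdots.
\]
They have integer coefficients and no zeros in $\HH$. They are modular functions
for $\Gamma_0(\ell)$ and $\Gamma_0(\ell^2)$, respectively \cite{N}.

On Laurent series in $q^{1/24}$ we define
\[
U\sum_ja(j)q^{j/24}=\sum_ja(\ell j)q^{j/24},
\]
so that $U\bigl(f(\tau)g(\ell\tau)\bigr)=g(\tau)\,Uf(\tau)$. Let
$G=\sum_np_{\ell,m}(n)q^{n-1/24}$. The coefficients of $U^kG$ are the numbers
$p_{\ell,m}(n)$ with $24n\equiv1\pmod{\ell^k}$.

Let $\epsilon_k$ be $1$ for odd $k$ and $0$ for even $k$, and define
\begin{equation}\label{eq:rec}
h_0=1,\qquad h_k=U\bigl(u^{\epsilon_k}\rho_{k-1}h_{k-1}\bigr)\quad(k\ge1).
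\end{equation}
From Lemma \ref{lem:gf} and the relation $1/\eta(\tau)=u(\tau)/\eta(\ell^2\tau)$
we find by induction that
\begin{equation}\label{eq:dissect}
U^kG=\frac{h_k}{\eta(\ell^{\epsilon_k}\tau)}
\prod_{i\ge k}\rho_i(q^{\ell^{i-k}}).
\end{equation}
Therefore Theorem \ref{thm:main} will follow once we show that
\begin{equation}\label{eq:goal}
h_k\in\ell^{e(k)}\Z[[q]]\qquad(k\ge1).
\end{equation}

We remark that \eqref{eq:ram5}--\eqref{eq:ram11} and \eqref{eq:rhocong} make
$UG$ congruent modulo $\ell^2$ to $0$ or to $U(1/\eta)$. This is why the moduli
$\ell$ and $\ell^2$ are easy. The argument says nothing modulo $\ell^3$.

\section{The $\ell$-adic size of a modular function}\label{sec:size}

Fix a field isomorphism between $\C$ and an algebraic closure of $\Q_\ell$. This
gives a valuation $v:\C\to\Q\cup\{\infty\}$ with $v(\ell)=1$ and residue field
$\overline{\F}_\ell$. A bar will denote reduction to the residue field.

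Let $h$ be a modular function for $\Gamma_1(\ell)$, and let
$\gamma\in\Gamma_0(\ell)$ have lower right entry $d$. Then $h\circ\gamma$ is
again a modular function for $\Gamma_1(\ell)$. It depends only on $\pm d$ modulo
$\ell$, and we denote it by $h^{\ang d}$. Let $\cF$ be the set of those $h$ such
that
\begin{enumerate}
\item[(i)] $h$ is holomorphic on $\HH$;
\item[(ii)] the $q$-expansion of every $h^{\ang d}$ lies in $\Z[[q]]$;
\item[(iii)] if $\ell=11$, then $h^{\ang d}=h$ for every $d$.
\end{enumerate}
Let $\cL$ consist of those $h\in\cF$ for which every $h^{\ang d}$ has constant
term zero. For $h\in\cF$ and rational $r\ge0$ we define
\begin{equation}\label{eq:Ndef}
N_h(r)=\inf\Bigl\{v(h(\tau))\;:\;\tau\in\HH,\ \
v(s(\tau))\ge-\frac{12r}{\ell+1}\Bigr\}.
\end{equation}

\begin{lemma}\label{lem:concave}
If $h\in\cF$ is not zero, then $N_h$ is finite and concave, and $N_h(0)\ge0$.
\end{lemma}

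\begin{proof}
On the curve $X_1(\ell)$, the function $s$ has a zero of order $\ell-1$ at each
of the $(\ell-1)/2$ cusps $\gamma\infty$, $\gamma\in\Gamma_0(\ell)$. It has no
other zeros, and it has poles at the remaining cusps. So its degree is
$D=(\ell-1)^2/2$, and every pole of $h$ is a pole of $s$. Hence the
characteristic polynomial of $h$ over $\C(s)$ has the form
\begin{equation}\label{eq:char}
\Phi(X)=X^D+\sum_{i=1}^Dc_i(s)X^{D-i},\qquad
c_i(s)=\sum_\nu c_{i\nu}s^\nu\in\C[s].
\end{equation}
If we specialize $s$ to a number $\sigma\ne0$, the roots of $\Phi$ are the values
$h(\tau)$ with $s(\tau)=\sigma$. By the Newton polygon, their least valuation is
$\min_iv(c_i(\sigma))/i$. The residue field is infinite, so for rational $x$ the
minimum of $v(c_i(\sigma))$ over all $\sigma\ne0$ with $v(\sigma)\ge-x$ is
$\min_\nu(v(c_{i\nu})-\nu x)$. Therefore
\begin{equation}\label{eq:Nformula}
N_h(r)=\min_{i,\nu}\ \frac1i\Bigl(v(c_{i\nu})-\frac{12\nu r}{\ell+1}\Bigr).
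\end{equation}
This is finite and concave.

Next, put $z=s^{1/(\ell-1)}=q+\cdots$. This series has $\ell$-integral rational
coefficients, and hence so does its inverse $q=\psi(z)$. Regarding each
$h^{\ang d}$ as a series in $q$, and listing the points above a small value of
$s$, we find that
\begin{equation}\label{eq:roots}
\Phi(X)=\prod_{d=1}^{(\ell-1)/2}\ \prod_{\omega^{\ell-1}=1}
\Bigl(X-h^{\ang d}\bigl(\psi(\omega z)\bigr)\Bigr).
\end{equation}
It follows that $v(c_{i\nu})\ge0$ for all $i$ and $\nu$, so $N_h(0)\ge0$.
\end{proof}

The next lemma says that a member of $\cL$ which grows slowly must be divisible
by $\ell$. We put
\[
\mu=\tfrac12,\ \tfrac14,\ \tfrac16\qquad\text{for}\qquad\ell=5,\ 7,\ 11,
\quad\text{respectively.}
\]

\begin{lemma}\label{lem:schwarz}
If $h\in\cL$ and $N_h(\ell)>-\ell\mu$, then $h\in\ell\cL$.
\end{lemma}

\begin{proof}
Suppose that $h\notin\ell\cL$. We show that for some $i$ the polynomial
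$\overline{c}_i$ is nonzero and
\begin{equation}\label{eq:degree}
\deg\overline{c}_i\ge\frac{(\ell+1)\mu}{12}\,i.
\end{equation}
By \eqref{eq:Nformula} this gives $N_h(\ell)\le-\ell\mu$, as required.

\noindent
\underline{Case 1.} $\ell=5$ or $7$. Here $(\ell+1)\mu/12=1/(\ell-1)$. One of
the roots in \eqref{eq:roots} has nonzero reduction, so $\overline\Phi\ne X^D$
and some $\overline c_i$ is nonzero. Every root is divisible by $z$, so $c_i$ is
divisible by $z^i$. Since $s=z^{\ell-1}$, this gives \eqref{eq:degree}.

\noindent
\underline{Case 2.} $\ell=11$. Here $(\ell+1)\mu/12=1/6$, and $\overline h\ne0$
by (iii). Let $E_4$ and $E_6$ be the normalized Eisenstein series, and let
$J=E_4^3/\Delta$, so that $J-1728=E_6^2/\Delta$. Modulo $11$ we have
\[
E_4E_6=1-264\sum_{n\ge1}\sigma_9(n)q^n\equiv1,\qquad s\equiv\Delta^{10},
\qquad1728\equiv1.
\]
Hence in $\F_{11}((q))$
\begin{equation}\label{eq:sbar}
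\overline s=\frac1{\overline J^{\,4}(\overline J-1)^6}.
\end{equation}
In particular $1,\overline J,\dots,\overline J^{\,9}$ are linearly independent
over $\F_{11}(\overline s)$.

The function $s$ has degree $10$ on $X_0(11)$. So the eleven functions
$1,J,\dots,J^9,h$ are linearly dependent over $\C(s)$. All the $q$-expansions
involved have integer coefficients. We may therefore choose a relation whose
coefficients lie in $\Z[s]$ and are not all divisible by $11$. By the
independence just noted, the coefficient of $h$ has nonzero reduction. Hence
$\overline h$ is a rational function of $\overline J$.

This rational function is nonzero, and it vanishes at $\overline J=\infty$
because $h\in\cL$. So it has a pole, of order $a\ge1$ say, at some point of
$\overline\F_{11}$. By \eqref{eq:sbar}, $\overline s$ has at worst a pole of
order $6$ there. Suppose that \eqref{eq:degree} fails for every nonzero
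$\overline c_i$. Then each term $\overline c_i(\overline s)\,\overline h^{D-i}$
has pole order less than $i+(D-i)a\le Da$ at that point, while $\overline h^D$
has pole order $Da$. This contradicts $\overline\Phi(\overline h)=0$.
\end{proof}

\section{The operator $U$ and its twists}\label{sec:U}

For an integer $b$ we write $\tau_b=(\tau+b)/\ell$. The following lemma is a form
of the Katz--Lubin theory of the canonical subgroup \cite[Chapter 3]{K}. We
include a proof.

\begin{lemma}\label{lem:KL}
If $v(s(\tau))\ge-12\ell/(\ell+1)$, then $v(s(\tau_b))=v(s(\tau))/\ell$ for every
$b$.
\end{lemma}

\begin{proof}
Let $\Lambda=\Z+\Z\tau$ and $\cE=\C/\Lambda$. For each of the $\ell+1$ subgroups
$H=\Lambda'/\Lambda$ of order $\ell$, put $y_H=\Delta(\Lambda')/\Delta(\Lambda)$.
Explicitly, these numbers are
\[
y_\infty=\ell^{12}s(\tau),\qquad
y_b=\frac{\Delta(\tau_b)}{\Delta(\tau)}=\frac1{s(\tau_b)}\quad(0\le b<\ell).
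\]
The product formula for $\Delta$ gives
$\prod_b\Delta(\tau_b)=\Delta(\tau)^{\ell+1}/\Delta(\ell\tau)$, so that
\begin{equation}\label{eq:norm}
\prod_{b=0}^{\ell-1}s(\tau_b)=s(\tau),\qquad\sum_Hv(y_H)=12.
\end{equation}
We claim that the minimum of $v(y_H)$ is attained by at least $\ell$ subgroups.
Note that $y_H$ is the ratio of the discriminants of $\cE/H$ and $\cE$, taken
with respect to differentials that correspond under the isogeny. We regard these
curves as defined over a sufficiently large finite extension of $\Q_\ell$.

Suppose first that $\cE$ is a Tate curve with parameter $Q$, where $v(Q)>0$. Its
quotient by the $\ell$-th roots of unity is the Tate curve with parameter
$Q^\ell$, and $v(y_H)=12+(\ell-1)v(Q)>0$. The other $\ell$ quotients are the Tate
curves whose parameters are the $\ell$-th roots of $Q$. For each of them
$v(y_H)=(1/\ell-1)v(Q)<0$. So the claim holds.

Otherwise $\cE$ and all the $\cE/H$ have good reduction, and we choose models
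with unit discriminant. The isogeny induces a homomorphism $a_HX+\cdots$ of
formal groups, with nonzero reduction, and $v(y_H)=12\,v(a_H)$. For a point $P$
of $\cE$, let $\kappa(P)$ be the valuation of its formal parameter if $P$ reduces
to the origin, and let $\kappa(P)=0$ otherwise. Then
\begin{equation}\label{eq:ultra}
\kappa(P+P')\ge\min\bigl(\kappa(P),\kappa(P')\bigr).
\end{equation}
So $\kappa$ takes a single value $\kappa_H$ on the nonzero points of $H$. By the
Weierstrass preparation theorem, $v(a_H)=(\ell-1)\kappa_H$. Any two of the
subgroups $H$ generate $\cE[\ell]$. By \eqref{eq:ultra}, their values $\kappa_H$
cannot both exceed the minimum. This proves the claim.

By hypothesis $v(y_\infty)\ge12/(\ell+1)$, which is the mean of the numbers
$v(y_H)$. If $y_\infty$ attains the minimum, then all these numbers are equal. If
it does not, then every $y_b$ attains the minimum. In both cases $v(s(\tau_b))$
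is independent of $b$, and the lemma follows from \eqref{eq:norm}.
\end{proof}

Now fix $\epsilon\in\{0,1\}$ and a positive multiple $t$ of $\ell$. For admissible
$\phi$ we define
\[
T_\phi h=U\bigl(u^\epsilon\rho_{\phi,t}\,h\bigr).
\]
In particular $T_1h=U(u^\epsilon h)$. We also put $\phi_{(d)}(w)=\phi(d^2w)$.

\begin{lemma}\label{lem:transfer}
Let $h\in\cF$, and let $\phi$ be admissible. Then $T_\phi h\in\cF$ and
\begin{equation}\label{eq:diamond}
(T_\phi h)^{\ang d}=T_{\phi_{(d)}}\bigl(h^{\ang d}\bigr).
\end{equation}
If $\epsilon=1$ or $h\in\cL$, then $T_\phi h\in\cL$. Moreover,
\begin{align}
N_{T_1h}(\ell)&\ge N_h(1)-1-\epsilon/2,\label{eq:est1}\\
N_{T_\phi h}(\ell)&\ge N_h(1)-2-\epsilon/2.\label{eq:est2}
\end{align}
\end{lemma}

\begin{proof}
Let $\zeta=e^{2\pi i/\ell}$, and write
$\phi(w)=\sum_{c\bmod\ell}\widehat\phi(c)\zeta^{cw}$. Since $\phi$ takes integer
values, $v(\widehat\phi(c))\ge-1$. Since $\ell\mid t$, the function $u^t$ is
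$(q)_\infty^{-t}$ times a series in $q^\ell$. So \eqref{eq:rho} becomes
\[
\rho_{\phi,t}=\sum_{c\bmod\ell}\widehat\phi(c)
\Bigl(\frac{u(\tau+c/\ell)}{u(\tau)}\Bigr)^t.
\]
For a function $f$ of period $1$ we have
$Uf(\tau)=\ell^{-1}\sum_{b\bmod\ell}f(\tau_b)$. Hence
\begin{equation}\label{eq:Tformula}
T_\phi h(\tau)=\frac1\ell\sum_{b,c\bmod\ell}\widehat\phi(c)\,u(\tau_b)^\epsilon
\Bigl(\frac{u(\tau_{b+c})}{u(\tau_b)}\Bigr)^th(\tau_b).
\end{equation}

Let $\gamma=\left(\begin{smallmatrix}a_1&a_2\\a_3&d\end{smallmatrix}\right)
\in\Gamma_0(\ell)$, and put $b'=d^2b+da_2$. Multiplying out, we see that
\begin{equation}\label{eq:matrix}
\begin{pmatrix}1&b\\0&\ell\end{pmatrix}\gamma
=\gamma'\begin{pmatrix}1&b'\\0&\ell\end{pmatrix},\qquad
\gamma'=\begin{pmatrix}a_1+ba_3&*\\ \ell a_3&d-a_3b'\end{pmatrix}
\in\Gamma_0(\ell^2).
\end{equation}
Thus $u((\gamma\tau)_b)=u(\tau_{b'})$ and
$h((\gamma\tau)_b)=h^{\ang d}(\tau_{b'})$. The map $b\mapsto b'$ permutes the
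residues modulo $\ell$, and $(b+c)'=b'+d^2c$. Also
$\widehat{\phi_{(d)}}(d^2c)=\widehat\phi(c)$. Substituting in
\eqref{eq:Tformula}, we obtain
\[
(T_\phi h)\circ\gamma=T_{\phi_{(d)}}\bigl(h^{\ang d}\bigr).
\]
So $T_\phi h$ is invariant under $\Gamma_1(\ell)$ and satisfies
\eqref{eq:diamond}. By \eqref{eq:Tformula} it is holomorphic on $\HH$ and
meromorphic at the cusps. Conditions (ii) and (iii) and the statement about $\cL$
follow from \eqref{eq:diamond}. For (iii) we use the fact that $\phi_{(d)}=\phi$
when $\ell=11$.

Finally, suppose that $v(s(\tau))\ge-12\ell/(\ell+1)$. By Lemma \ref{lem:KL} we
have $v(s(\tau_b))\ge-12/(\ell+1)$, so that $v(h(\tau_b))\ge N_h(1)$. Since
$u(\tau_b)^{24}=s(\tau_b)s(\tau)$, the same lemma gives
\[
v(u(\tau_b))=\frac{\ell+1}{24\ell}\,v(s(\tau))\ge-\frac12.
\]
This valuation does not depend on $b$. So the $t$-th powers in
\eqref{eq:Tformula} have valuation zero, however large $t$ may be. Now
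\eqref{eq:est2} follows from \eqref{eq:Tformula}. If $\phi=1$, then every
$\widehat\phi(c)$ is $0$ or $1$, and we obtain \eqref{eq:est1}.
\end{proof}

\section{Refinement of the congruences of Watson and Atkin}\label{sec:proof}

We put
\[
\alpha_0=\frac{6\ell+7}{2(\ell^2-1)},\qquad
\alpha_1=\frac{7\ell+6}{2(\ell^2-1)}.
\]
These numbers are the solution of the two equations
\begin{equation}\label{eq:fixed}
\ell\alpha_\epsilon=\alpha_{1-\epsilon}+3+\epsilon/2\qquad(\epsilon=0,1).
\end{equation}
For $\epsilon=0,1$ we define
\[
\cL_\epsilon=\{h\in\cL\;:\;N_h(1)\ge-\alpha_\epsilon\}.
\]
All the numerical information that we need is in Table \ref{table2}.

\begin{table}[ht]
\caption{}\label{table2}
\[
\renewcommand\arraystretch{1.15}
\begin{array}{|c|c|c|c|}
\hline
\ell&\alpha_1+1&\alpha_0+3/2&\ell\mu\\
\hline
5&89/48&109/48&120/48\\
7&151/96&193/96&168/96\\
11&323/240&433/240&440/240\\
\hline
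\end{array}
\]
\end{table}

The table shows that $3/2<\ell\mu$ in every case, and that
\begin{equation}\label{eq:ineq}
\alpha_{1-\epsilon}+1+\epsilon/2<\ell\mu\qquad
\text{unless }(\ell,\epsilon)=(7,1).
\end{equation}

\begin{lemma}\label{lem:step}
We have $Uu\in\ell\cL_1$. Furthermore, let $\epsilon\in\{0,1\}$, let $\phi$ be
admissible, let $t$ be a positive multiple of $\ell$, and let
$h\in\cL_{1-\epsilon}$. Then
\[
U\bigl(u^\epsilon\rho_{\phi,t}\,h\bigr)\in
\begin{cases}
\cL_\epsilon,&\text{if $(\ell,\epsilon)=(7,1)$},\\
\ell\cL_\epsilon,&\text{otherwise}.
\end{cases}
\]
\end{lemma}

\begin{proof}
We begin with the second statement. By Lemma \ref{lem:transfer}, both $T_1h$ and
$T_\phi h$ lie in $\cL$. Suppose that $(\ell,\epsilon)\ne(7,1)$. Then
\eqref{eq:est1} and \eqref{eq:ineq} give $N_{T_1h}(\ell)>-\ell\mu$, so
$T_1h\in\ell\cL$ by Lemma \ref{lem:schwarz}. By \eqref{eq:diamond} and
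\eqref{eq:rhocong}, for every $d$
\[
(T_\phi h)^{\ang d}=T_{\phi_{(d)}}\bigl(h^{\ang d}\bigr)
\equiv\phi(0)\,T_1\bigl(h^{\ang d}\bigr)
=\phi(0)\,(T_1h)^{\ang d}\equiv0\pmod\ell.
\]
Hence $g=\ell^{-1}T_\phi h$ lies in $\cL$. If $(\ell,\epsilon)=(7,1)$, we put
$g=T_\phi h$ instead.

In either case, \eqref{eq:est2} and \eqref{eq:fixed} give
\[
N_g(\ell)\ge-\alpha_{1-\epsilon}-3-\epsilon/2=-\ell\alpha_\epsilon.
\]
We may assume that $g\ne0$. Then by Lemma \ref{lem:concave}
\begin{equation}\label{eq:interpolate}
N_g(1)\ge\Bigl(1-\frac1\ell\Bigr)N_g(0)+\frac1\ell N_g(\ell)\ge-\alpha_\epsilon,
\end{equation}
so that $g\in\cL_\epsilon$.

For the first statement, apply Lemma \ref{lem:transfer} with $h=1$ and
$\epsilon=1$. We find that $Uu\in\cL$ and $N_{Uu}(\ell)\ge-3/2>-\ell\mu$. By Lemma
\ref{lem:schwarz}, $g=\ell^{-1}Uu$ lies in $\cL$. Since
$N_g(\ell)\ge-5/2>-\ell\alpha_1$, we conclude as in \eqref{eq:interpolate} that
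$g\in\cL_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We claim that the functions \eqref{eq:rec} satisfy
\[
h_k\in\ell^{e(k)}\cL_{\epsilon_k}\qquad(k\ge1).
\]
Since $h_1=Uu$, the case $k=1$ is the first statement of Lemma \ref{lem:step}. For
$k\ge2$, the difference $e(k)-e(k-1)$ is $0$ if $(\ell,\epsilon_k)=(7,1)$, and is
$1$ otherwise. So the claim follows by induction from the second statement,
applied to $h=\ell^{-e(k-1)}h_{k-1}$. This proves \eqref{eq:goal}, and with it the
theorem.
\end{proof}

Summing over $m$, we recover \eqref{eq:RWA}. The one exception in
\eqref{eq:ineq} corresponds to the well-known failure of Ramanujan's original
conjecture modulo $7^3$.

\section{Generalization to other statistics of $t$-cores}\label{sec:general}

Let $t>1$ be a power of $\ell$. By \cite{GKS}, the $t$-cores correspond
bijectively to the vectors $(n_0,\dots,n_{t-1})\in\Z^t$ with sum zero, and the size
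of the core is $\frac t2\sum n_j^2+\sum jn_j$. To a partition $\pi$ we attach the
vector $\vec x(\pi)$ with coordinates
\[
x_j=tn_j+j-\frac{t-1}2\qquad(0\le j<t),
\]
where $(n_0,\dots,n_{t-1})$ belongs to the $t$-core of $\pi$. These coordinates
have sum zero and form a complete set of residues modulo $t$. Moreover,
\begin{equation}\label{eq:Q}
Q(\vec x):=\frac1{2t}\sum_jx_j^2=\abs{\pi_{t\text{-core}}}+\frac{t^2-1}{24}.
\end{equation}

Let $M\ge t$ be another power of $\ell$. The \emph{type} of $\pi$ is the orbit of
$\vec x(\pi)$ in $(\Z/M\Z)^t$ under permutation of the coordinates and
multiplication by integers prime to $\ell$. For instance, the type determines
$\gcd(F(\vec x),M)$ for every homogeneous symmetric polynomial $F$ with integer
coefficients. Let $p_S(n)$ be the number of partitions of $n$ of type $S$.

\begin{theorem}\label{thm:types}
There is an integer $c\ge0$, depending only on $t$ and $M$, such that for every
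type $S$ and every $k\ge1$
\[
\ell^c\,p_S(n)\equiv0\pmod{\ell^{e(k)}}
\qquad\text{if}\quad24n\equiv1\pmod{\ell^k}.
\]
\end{theorem}

\begin{proof}
There are finitely many types, so we may fix $S$. Let $A$ be the lattice of
vectors in $\Z^t$ with sum zero. Let $\Theta_S$ be the sum of $q^{Q(\vec x)}$ over
all $\vec x\in A$ whose residue modulo $M$ lies in $S$. Exactly one of the $t!$
rearrangements of such a vector comes from a $t$-core. By \eqref{eq:Q} and
\eqref{eq:coregf},
\[
\Theta:=\sum_{S'}\Theta_{S'}=t!\,\frac{\eta(t\tau)^t}{\eta(\tau)},
\]
where the sum is over all types. So $f_0=\Theta_S/\Theta$ is holomorphic on $\HH$
and lies in $\Z[[q]]$. Littlewood's bijection gives
\[
\sum_{n\ge0}p_S(n)q^{n-1/24}=\frac{f_0}{\eta}.
\]

The lattice $MA$, with the form $Q$, is even and has even rank. Its determinant is
a power of $\ell$, and hence so is its level $R$. Its dual contains $A$. For
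$\vec y\in A$ let $\theta_{\vec y}=\sum_{\vec x\in\vec y+MA}q^{Q(\vec x)}$. The
transformation law for theta series \cite[Chapter IX]{Sch} says that for
$\gamma=\left(\begin{smallmatrix}a_1&a_2\\a_3&d\end{smallmatrix}\right)
\in\Gamma_0(R)$
\[
\theta_{\vec y}(\gamma\tau)=\chi(d)\,e^{2\pi ia_1a_2Q(\vec y)}
(a_3\tau+d)^{(t-1)/2}\,\theta_{a_1\vec y}(\tau),
\]
where the character $\chi$ does not depend on $\vec y$. For the cosets that make
up $\Theta_S$, the number $Q(\vec y)$ is an integer by \eqref{eq:Q}, and
multiplication by $a_1$ permutes these cosets. The same holds for $\Theta$. Hence
$f_0$ is a modular function for $\Gamma_0(R)$.

Put $f_k=U(u^{\epsilon_k}f_{k-1})$. Then $f_k\in q\Z[[q]]$ for $k\ge1$, and
$U^k(f_0/\eta)=f_k/\eta(\ell^{\epsilon_k}\tau)$ as in \eqref{eq:dissect}. By
\eqref{eq:matrix}, the operator $U$ carries modular functions for
$\Gamma_0(\ell^a)$ to modular functions for $\Gamma_0(\ell^{a-1})$ when $a\ge2$. So
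for some $k_0\ge1$ the function $f_{k_0}$ is invariant under $\Gamma_0(\ell)$, and
therefore lies in $\cL$. By Lemma \ref{lem:concave},
$\ell^{c_0}f_{k_0}\in\cL_{\epsilon_{k_0}}$ for some integer $c_0\ge0$. Lemma
\ref{lem:step}, with $\phi=1$, now gives
\[
\ell^{c_0}f_k\in\ell^{e(k)-e(k_0)}\cL_{\epsilon_k}\qquad(k\ge k_0).
\]
The theorem follows with $c=c_0+e(k_0)$, the cases $k<k_0$ being trivial.
\end{proof}

The cyclic maps of Garvan, Kim and Stanton \cite{GKS} change only the $\ell$-core
of a partition, so they preserve the hook-rank. Hence, when $24n\equiv1\pmod\ell$,
their $\ell$-core crank divides the partitions counted by $p_{\ell,m}(n)$ into
$\ell$ equal classes. We have not found a bijective proof of Theorem
\ref{thm:main} for general $k$. Also, the definition of the hook-rank depends on
the prime $\ell$, which leads to the following question.

\medskip
\noindent
\textbf{Problem}. Is there one natural statistic that refines \eqref{eq:RWA} for
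$\ell=5$, $7$ and $11$ simultaneously?

\begin{thebibliography}{99}

\bibitem{An}
G. E. Andrews,
\textit{On a partition function of Richard Stanley},
Electron. J. Combin. \textbf{11}(2) (2004), R1.

\bibitem{AG}
G. E. Andrews and F. G. Garvan,
\textit{Dyson's crank of a partition},
Bull. Amer. Math. Soc. (N.S.) \textbf{18} (1988), 167--171.

\bibitem{At}
A. O. L. Atkin,
\textit{Proof of a conjecture of Ramanujan},
Glasgow Math. J. \textbf{8} (1967), 14--32.

\bibitem{ASD}
A. O. L. Atkin and P. Swinnerton-Dyer,
\textit{Some properties of partitions},
Proc. London Math. Soc. (3) \textbf{4} (1954), 84--106.

\bibitem{BG}
A. Berkovich and F. G. Garvan,
\textit{On the Andrews-Stanley refinement of Ramanujan's partition congruence
modulo $5$ and generalizations},
Trans. Amer. Math. Soc. \textbf{358} (2006), 703--726.

\bibitem{BCMO}
K. Bringmann, W. Craig, J. Males and K. Ono,
\textit{Distributions on partitions arising from Hilbert schemes and hook
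lengths},
Forum Math. Sigma \textbf{10} (2022), e49.

\bibitem{Ca}
F. Calegari,
\textit{Congruences between modular forms},
lecture notes, Arizona Winter School, 2013.

\bibitem{CCG}
D. Chen, R. Chen and F. Garvan,
\textit{Congruences modulo powers of $5$ and $7$ for the crank and rank parity
functions and related mock theta functions},
arXiv:2407.07107.

\bibitem{CKL}
D. Choi, S.-Y. Kang and J. Lovejoy,
\textit{Partitions weighted by the parity of the crank},
J. Combin. Theory Ser. A \textbf{116} (2009), 1034--1046.

\bibitem{Dw}
B. Dwork,
\textit{The $U_p$ operator of Atkin on modular functions of level $2$ with growth
conditions},
Modular Functions of One Variable III, Lecture Notes in Math. 350,
Springer, 1973, 57--67.

\bibitem{Dy}
F. J. Dyson,
\textit{Some guesses in the theory of partitions},
Eureka (Cambridge) \textbf{8} (1944), 10--15.

\bibitem{FKO}
A. Folsom, Z. A. Kent and K. Ono,
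\textit{$\ell$-adic properties of the partition function},
Adv. Math. \textbf{229} (2012), 1586--1609.

\bibitem{G1}
F. G. Garvan,
\textit{The crank of partitions mod $8$, $9$ and $10$},
Trans. Amer. Math. Soc. \textbf{322} (1990), 79--94.

\bibitem{G2}
F. G. Garvan,
\textit{Some congruences for partitions that are $p$-cores},
Proc. London Math. Soc. (3) \textbf{66} (1993), 449--478.

\bibitem{GKS}
F. Garvan, D. Kim and D. Stanton,
\textit{Cranks and $t$-cores},
Invent. Math. \textbf{101} (1990), 1--17.

\bibitem{GO}
A. Granville and K. Ono,
\textit{Defect zero $p$-blocks for finite simple groups},
Trans. Amer. Math. Soc. \textbf{348} (1996), 331--347.

\bibitem{JK}
G. James and A. Kerber,
\textit{The Representation Theory of the Symmetric Group},
Addison-Wesley, Reading, MA, 1981.

\bibitem{K}
N. M. Katz,
\textit{$p$-adic properties of modular schemes and modular forms},
Modular Functions of One Variable III, Lecture Notes in Math. 350,
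Springer, 1973, 69--190.

\bibitem{N}
M. Newman,
\textit{Construction and application of a class of modular functions II},
Proc. London Math. Soc. (3) \textbf{9} (1959), 373--387.

\bibitem{Ol}
J. B. Olsson,
\textit{McKay numbers and heights of characters},
Math. Scand. \textbf{38} (1976), 25--42.

\bibitem{Sch}
B. Schoeneberg,
\textit{Elliptic Modular Functions},
Springer, Berlin, 1974.

\bibitem{St}
R. P. Stanley,
\textit{Some remarks on sign-balanced and maj-balanced posets},
Adv. in Appl. Math. \textbf{34} (2005), 880--902.

\bibitem{W}
G. N. Watson,
\textit{Ramanujans Vermutung \"uber Zerf\"allungsanzahlen},
J. Reine Angew. Math. \textbf{179} (1938), 97--128.

\end{thebibliography}

\end{document}
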